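\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\title{Non-perturbative bounds on Lyapunov exponents \\
of an Anderson model on a strip with arbitrary disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}
\newtheorem{proposi}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\EE}{{\bf E}}
\newcommand{\PP}{{\bf P}}
\newcommand{\Oo}{{\cal O}}
\newcommand{\Tt}{{\cal T}}
\newcommand{\Pp}{{\cal P}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\HS}{{\rm HS}}

\begin{document}

\maketitle

\begin{abstract}
For every non-zero coupling constant and almost every energy, the localization length of the Anderson model on a strip of large width $L$ is shown to be at most $\exp(C\log^2L)$. The single-site distribution only needs a finite, non-zero variance, so Bernoulli potentials are included. The proof combines a martingale estimate for the reflection matrix with the factorization theorem of prediction theory. It shows that a fixed fraction of the open channels closes each time the length of the strip is multiplied by a power of $L$.
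\end{abstract}

\section{Main result and discussion}
\label{sec-results}

A disordered wire with $L$ sites per slice is modelled by the operator
$$
(H_L(\lambda)\psi)(n)\;=\;-\psi(n+1)-\psi(n-1)+h(n)\psi(n)\;,
\qquad h(n)\;=\;\Delta_L+\lambda V(n)\;,
$$
on $\ell^2(\ZZ,\CC^L)$. The transverse part $\Delta_L$ may be any real symmetric matrix with $\|\Delta_L\|\leq L$. This covers planar strips with periodic or Dirichlet boundary conditions, as well as bars over any graph with $L$ vertices. The potential is $V(n)={\rm diag}(v(n,1),\ldots,v(n,L))$, with independent, identically distributed real entries of mean zero and variance one. Nothing else is assumed about their distribution. The main example to keep in mind is $v=\pm1$.

At a real energy $E$, solutions of the Schr\"odinger equation are propagated by
$$
T_N\;=\;T(N)\cdots T(1)\;,\qquad
T(n)\;=\;\begin{pmatrix}h(n)-E&-{\bf 1}\\ {\bf 1}&0\end{pmatrix}\;.
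$$
Let $s_1\geq s_2\geq\ldots$ denote the singular values of a matrix. The non-negative Lyapunov exponents are the almost sure limits \cite{BL}
$$
\gamma_l(E)\;=\;\lim_{N\to\infty}\frac1N\,\log s_l(T_N)\;,\qquad l=1,\ldots,L\;,
$$
and $1/\gamma_L(E)$ is the localization length. Sets of energies will be measured with the Cauchy distribution $\mu_0(dE)=dE/(\pi(1+E^2))$.

\begin{theo}
\label{theo-main}
There is a constant $C$, depending only on the single-site distribution, for which the following holds.

\noindent{\rm (i)} Let $L\geq1$, $\lambda\neq0$ and $0<\epsilon\leq\frac12$, and set
\begin{equation}
\label{eq-xi}
\xi\;=\;\exp\left(C\,\log\frac L\epsilon\,\Big(\log\frac L\epsilon+\big|\log|\lambda|\big|\Big)\right)\;.
\end{equation}
Then $\gamma_L(E)\geq1/\xi$ for all $E$ outside a set of $\mu_0$-measure at most $\epsilon$.

\noindent{\rm (ii)} Fix $\lambda\neq0$ and a sequence $(\Delta_L)_{L\geq1}$. For Lebesgue almost every $E$ and all sufficiently large $L$,
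$$
\gamma_L(E)\;\geq\;\exp\left(-12\,C\log^2L\right)\;.
$$
\end{theo}

The proof also gives decay of the Green function in finite volume, stated as Theorem~\ref{theo-green} in Section~\ref{sec-iteration}.

\vspace{.2cm}

For the standard strip, positivity of $\gamma_L$ and localization are known for singular distributions \cite{GM,KLS}, but these results do not say how $\gamma_L$ depends on $L$. Under the present hypothesis on the distribution, Schulz-Baldes \cite{SB} proved $\gamma_L\geq\lambda^2/(8L)+\Oo(\lambda^3)$ at non-resonant energies of the free spectrum. As he points out, the error is not controlled in $L$ or $E$. Hence that estimate gives no information on wide strips at fixed $\lambda$.

The published bounds at fixed $\lambda$ require a density. Bourgain \cite{Bou} obtained a lower bound on $\gamma_L$ that is roughly exponential in $-L$. Binder, Goldstein and Voda \cite{BGV} obtained $e^{-CL^2}$ by a different method. Polynomial and even sharp bounds are known for band matrices and block models \cite{Sch,Dr1,Dr2}, in which each slice carries of the order of $L^2$ continuous random variables. For Bernoulli potentials there are quantitative results for $L=1$ \cite{SVW}, and localization is known near the spectral edge of $\ZZ^d$ \cite{DS,LLZ}. We know of no earlier explicit bound on $\gamma_L$ for a weak Bernoulli potential that holds in the bulk of the spectrum for all widths.

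\vspace{.2cm}

The proof runs as follows. An absorbing lead is attached to the left end of the wire. Its reflection matrix is bounded, so its martingale increments are small at most positions. Thus changing one distant potential value has almost no effect, once the potential further to the right is averaged out (Section~\ref{sec-martingale}). Before averaging, the effect of this change is essentially the square of the incoming wave at that site, which is not small if a channel is open. The difficulty is that the average of this complex square could vanish.

At a complex energy there is no such cancellation, because the far right part of the wire is invisible. Unfortunately the wave coming from the lead is then damped as well. We therefore replace the transmission matrix by an outer function with nearly the same modulus on the real axis (Section~\ref{sec-outer}). Jensen's inequality bounds the norm of this function, while its determinant counts the open channels. Comparing the two shows that a quarter of the channels close over a polynomial increase in length (Section~\ref{sec-step}). About $\log L$ repetitions close them all.

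Excluding open channels by means of harmonic functions of the energy is Kotani's idea \cite{Kot}, extended to strips by Kotani and Simon \cite{KS}. Fractional moments are used in the spirit of \cite{AM}, except that the average is over the energy. The factorization theorem is due to Wiener and Masani \cite{WM} and to Helson and Lowdenslager \cite{HL}. What appears to be new is its combination with the martingale estimate.

\vspace{.2cm}

Theorem~\ref{theo-main} falls short of the physical prediction in two respects. The localization length should be at most of order $L/\lambda^2$ at weak disorder \cite{Tho}, whereas our bound is quasi-polynomial. Moreover, a small set of energies is excluded. The density of states of a Bernoulli model may be singular, so we make no claim about all eigenfunctions. Section~\ref{sec-insights} comments on both points.

On $\ZZ^2$, the recent preprint \cite{OAI} establishes pure point spectrum at every coupling for the uniform distribution. It too works with absorbing leads, but it relies on tuning potential values continuously. That is impossible for a Bernoulli variable, and the two-dimensional problem for such variables is not settled here.

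\section{Analysis of the Green function}
\label{sec-green}

\subsection{Green matrices with an absorbing lead}

Only slices $n\geq0$ are needed. Let $\pi_n$ be the projection on the $n$th slice. For $0\leq p\leq q$, let $H_{[p,q]}$ be the restriction of $H_L(\lambda)-\imath\pi_0$ to the slices $p,\ldots,q$. For $z=E+\imath\eta$ with $\eta\geq0$, set $G_{[p,q]}=(H_{[p,q]}-z)^{-1}$, and write $G_{[p,q]}(m,n)$ for its $L\times L$ blocks.

If $p\geq1$, then $H_{[p,q]}$ is self-adjoint, and the inverse exists except at finitely many real points. If $p=0$, it exists for all $\eta\geq0$. Indeed, a vector in the kernel has to vanish on slice $0$, and then everywhere by the recursion. Hence $G_{[0,q]}$ is rational in $z$ and bounded on the closed upper half-plane.

Each $G=G_{[p,q]}$ satisfies $G^t=G$, $\|G\|\leq1/\eta$ and the Ward identity
\begin{equation}
\label{eq-ward}
\im G\;=\;G^*(\eta+\pi_0)\,G\;=\;G\,(\eta+\pi_0)\,G^*\;.
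\end{equation}
For $p=0$ this gives $G(0,0)^*G(0,0)\leq\im G(0,0)$, so that $\|G(0,0)\|\leq1$. For $p\leq m\leq k<n\leq q$, the resolvent identity reads
\begin{align}
G(m,n)&\;=\;G_{[p,k]}(m,k)\,G(k+1,n)\;=\;G(m,k)\,G_{[k+1,q]}(k+1,n)\;,\label{eq-res1}\\
G(m,m)&\;=\;G_{[p,k]}(m,m)+G_{[p,k]}(m,k)\,G(k+1,k+1)\,G_{[p,k]}(m,k)^t\;.\label{eq-res2}
\end{align}
The Schur complement formula, with terms for empty intervals omitted, is
\begin{equation}
\label{eq-schur}
G(n,n)^{-1}=h(n)-\imath\delta_{n,0}-z-G_{[p,n-1]}(n-1,n-1)-G_{[n+1,q]}(n+1,n+1)\,.
\end{equation}
We need the following estimate of Combes--Thomas type.

\begin{lemma}
\label{lem-range}
Let $0<\eta\leq\frac12$ and $\ell=2\lceil4\eta^{-1}\log\eta^{-1}\rceil$. If $q>n+\ell$, then
$$
\|G_{[0,q]}(n,n)-G_{[0,n+\ell]}(n,n)\|\;\leq\;\eta\;.
$$
\end{lemma}

\noindent{\bf Proof.} For a unit vector $u_0\in\CC^L$, set $u(k)=G_{[0,n+\ell]}(k,n)u_0$ and $\tau_k=\sum_{j\geq k}\|u(j)\|^2$. Let $k\geq n$. Pair the equation for $u$ with the restriction of $u$ to the slices $j>k$ and take imaginary parts. This gives
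$$
\eta\,\tau_{k+1}\;\leq\;\|u(k)\|\,\|u(k+1)\|\;\leq\;\tfrac12(\tau_k-\tau_{k+2})\;.
$$
Hence $(1+2\eta)\tau_{k+2}\leq\tau_k$. Since $\tau_n\leq\eta^{-2}$ and $1+2\eta\geq e^\eta$, we obtain $\|G_{[0,n+\ell]}(n+\ell,n)\|^2\leq\eta^2$. Now use (\ref{eq-res2}). \hfill$\Box$

\subsection{Averages over the energy}
\label{sec-averages}

For $0\leq\eta\leq\frac12$, let $\mu_\eta$ be the Cauchy distribution of width $1-\eta$. It is the harmonic measure of the line $\im z=\eta$ as seen from $\imath$. We write
$$
\langle X\rangle_\eta\;=\;\EE\int X(E+\imath\eta)\,\mu_\eta(dE)\;,
\qquad
P_z[f]\;=\;\frac{\im z}{\pi}\int\frac{f(E')\,dE'}{|E'-z|^2}\;.
$$
Unless stated otherwise, probabilities refer to $\PP\otimes\mu_\eta$. Widths of Cauchy distributions add under convolution, so
\begin{equation}
\label{eq-semigroup}
\langle P_z[f]\rangle_\eta\;=\;\langle f\rangle_0\;.
\end{equation}
Every non-negative harmonic function $u$ on the upper half-plane satisfies $\int u\,d\mu_\eta\leq u(\imath)$.

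Recall that the Smirnov class is an algebra of analytic functions. It contains the bounded functions and those with non-negative imaginary part. Its members have boundary values almost everywhere and obey $\log|f(z)|\leq P_z[\log|f|]$; see \cite{Dur}. Applying this to matrix elements, one finds for a matrix $F$ with entries in this class
\begin{equation}
\label{eq-jensen}
\log\|F(z)\|\;\leq\;P_z[\log\|F\|]\;,\qquad
\|F(z)\|^{1/2}\;\leq\;P_z[\,\|F\|^{1/2}]\;.
\end{equation}
The next lemma is Kolmogorov's inequality.

\begin{lemma}
\label{lem-kolmogorov}
Let $F$ be a block $G_{[p,q]}(m,n)$, or its average over some of the random variables. {\rm(}On the real axis, $F$ means the boundary value of that average.{\rm)} Then the entries of $F$ are in the Smirnov class, and $\int\|F\|^{1/2}d\mu_\eta\leq3L^2$.
\end{lemma}

\noindent{\bf Proof.} As $G^t=G$, each entry is a difference of two functions $f=\frac14u^tGu$, or of their averages, where $u$ is real and $\|u\|\leq2$. These satisfy $\im f\geq0$ and $|f(\imath)|\leq1$. Therefore $|f|^{1/2}\leq\sqrt2\,{\rm Re}\,(-\imath f)^{1/2}$, and the right side is harmonic. So $\int|f|^{1/2}d\mu_\eta\leq\sqrt2$. Summing over the entries completes the proof. \hfill$\Box$

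\vspace{.2cm}

Since the distribution of $v$ is not a point mass, there is $c_0\in(0,1]$ such that
\begin{equation}
\label{eq-c0}
\PP(|v-t|\geq c_0)\;\geq\;c_0\qquad\mbox{for all }t\in\RR\;.
\end{equation}
From now on, $\sigma$ is a parameter with
\begin{equation}
\label{eq-sigma}
\sigma\;\geq\;\sigma_0\;,\qquad \max\{L,|\lambda|,|\lambda|^{-1}\}\;\leq\;e^{\sigma/100}\;.
\end{equation}
The large constant $\sigma_0$ and all constants implicit in $\Oo(\cdot)$ depend only on $c_0$.

Call $X\geq0$ {\sl tame} if $\langle X^{1/2}\rangle_\eta\leq e^{\sigma/10}$, at the height $\eta$ under consideration. Any sum of at most five of the following quantities is tame: norms of blocks as in Lemma~\ref{lem-kolmogorov}, $\|h(n)\|$, $|z|$, $(c_0|\lambda|)^{-1}$ and $1$. For tame $X$, Markov's inequality and $\log_+y\leq2y^{1/2}$ give
\begin{equation}
\label{eq-tame}
{\rm Prob}(X>e^\sigma)\;\leq\;e^{-2\sigma/5}\;,\qquad
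\langle\log_+(e^{-\sigma}X)\rangle_\eta\;\leq\;2\,e^{-2\sigma/5}\;.
\end{equation}
Errors will be expressed in terms of $\rho=L\,e^{-2\sigma/5}$.

\subsection{Counting open channels}

Transmission through $N$ slices is described by $K_N=G_{[1,N]}(1,N)$. For an $L\times L$ matrix $A$ and $S\in\RR$, define
$$
\Phi_S(A)\;=\;\sum_{j=1}^L\big(S+\log s_j(A)\big)_+
\;=\;\max_{0\leq k\leq L}\big(kS+\log\|\Lambda^kA\|\big)\;.
$$
For large $S$, the ratio $\Phi_S(K_N)/S$ is a soft count of the channels whose amplitude exceeds $e^{-S}$. The second expression for $\Phi_S$, together with (\ref{eq-jensen}), shows that
\begin{equation}
\label{eq-phi}
\Phi_{S+S'}(AB)\;\leq\;\Phi_S(A)+\Phi_{S'}(B)\;,\qquad
\Phi_S(K_N(z))\;\leq\;P_z[\Phi_S(K_N)]\;.
\end{equation}
If $\|A\|$ is tame, then $\langle\Phi_{-\sigma}(A)\rangle_\eta\leq2\rho$ by (\ref{eq-tame}). Placing wires in series therefore raises the level $S$ at little cost.

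\begin{lemma}
\label{lem-series}
If $r\geq1$ and $N'\geq r(N+1)$, then
$$
\langle\Phi_{r(S-\sigma)}(K_{N'})\rangle_0\;\leq\;r\,\langle\Phi_S(K_N)\rangle_0+2r\rho\;.
$$
\end{lemma}

\noindent{\bf Proof.} By (\ref{eq-res1}),
$$
G_{[p,N']}(p,N')\;=\;G_{[p,p+N-1]}(p,p+N-1)\;G_{[p,N']}(p+N,N')\;.
$$
If $p+N<N'$, the last factor equals
$$
G_{[p,N']}(p+N,p+N)\;G_{[p+N+1,N']}(p+N+1,N')\;.
$$
Starting from $p=1$ and iterating, we write $K_{N'}$ as a product of $r$ matrices distributed like $K_N$ and $r$ matrices of tame norm. Apply the first inequality in (\ref{eq-phi}). \hfill$\Box$

\vspace{.2cm}

The quantity to be controlled inductively is
$$
\varphi(N)\;=\;\frac1{540\,\sigma}\,\langle\Phi_{540\sigma}(K_N)\rangle_0\;.
$$
The numerical constants here and below are chosen for convenience. By (\ref{eq-tame}), $\varphi(N)\leq2L$ for all $N$.

\subsection{Open channels at complex energies}

Consider the wire to the left of a slice $n$, with
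\begin{equation}
\label{eq-aM}
a\;=\;G_{[0,n-1]}(0,n-1)\;,\qquad M\;=\;G_{[0,n-1]}(n-1,n-1)\;.
\end{equation}
On the real axis, (\ref{eq-ward}) gives $\im M=a^*a$. The next lemma shows that slightly above the axis, the effective rank of $\im M$ is controlled by the last $N$ slices.

\begin{lemma}
\label{lem-count}
Let $n\geq N+2$ and $\eta=e^{-100\sigma}/N$. Let $g(z)$ be the number of eigenvalues of $\im M(z)$ exceeding $e^{-90\sigma}$. Then
$$
\langle g\rangle_\eta\;\leq\;\tfrac98\,\varphi(N)+3\rho\;.
$$
\end{lemma}

\noindent{\bf Proof.} Write $G=G_{[0,n-1]}$, $k=n-N-1$ and $K=G_{[k+1,n-1]}(k+1,n-1)$. Then $K$ is distributed like $K_N$. By (\ref{eq-ward}),
$$
\im M\;=\;\sum_{m=0}^{n-1}(\eta+\delta_{m,0})\,G(m,n-1)^*G(m,n-1)\;.
$$
For $m\leq k$ we have $G(m,n-1)=G(m,k)K$. Using (\ref{eq-ward}) once more, these terms sum to at most $\|G(k,k)\|\,K^*K$.

For the other terms, add a second lead by setting $G'=(H_{[0,n-1]}-\imath\pi_{n-1}-z)^{-1}$. The resolvent identity and the Ward identity for $G'$ give
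$$
G(m,n-1)\;=\;G'(m,n-1)\,({\bf 1}-\imath M)\;,\qquad
\|G'(m,n-1)\|^2\;\leq\;\Tr\im G'(m,m)\;.
$$
The trace is non-negative and harmonic in $z$, and it is at most $L$ at $z=\imath$. Hence its mean $W$ over the $N$ slices $k<m<n$ satisfies $\langle W\rangle_\eta\leq L$, so $W$ is tame. Altogether,
$$
\im M\;\leq\;\|G(k,k)\|\,K^*K+\eta N\,(1+\|M\|)^2\,W\;.
$$
Outside a set of probability $3e^{-2\sigma/5}$, the right side is at most $e^\sigma K^*K+e^{-97\sigma}$. In that case
$$
g\;\leq\;\#\{j: s_j(K)>e^{-60\sigma}\}\;\leq\;\frac{\Phi_{540\sigma}(K)}{480\,\sigma}\;.
$$
On the exceptional set, use $g\leq L$. The claim now follows from the second inequality in (\ref{eq-phi}) and from (\ref{eq-semigroup}). \hfill$\Box$

\section{Random reflection from a single site}
\label{sec-reflection}

Throughout this section $N\geq1$ is fixed, and
$$
\delta\;=\;e^{-30\sigma}\;,\qquad \eta\;=\;e^{-100\sigma}/N\;,\qquad
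J\;=\;\lceil\delta^{-2}\rceil\;,\qquad q\;=\;(J+1)(\ell+1)\;,
$$
with $\ell$ as in Lemma~\ref{lem-range}. Write $G=G_{[0,q]}$ and $R=G(0,0)$. The reflection matrix of the lead is ${\bf 1}+2\imath R$, but all we use is $\|R\|\leq1$.

\subsection{Martingale estimate}
\label{sec-martingale}

Let $\EE_{>k}$ denote integration over the potential in the slices beyond $k$. Let $v'$ be one further independent copy of $v$, which is included in the expectation $\EE$. Given a slice $n$ and a site $x\in\{1,\ldots,L\}$, a superscript $x$ indicates that $v(n,x)$ is replaced by $v'$. Define
$$
\Tt_x(z)\;=\;\EE_{>n+\ell}\big(G(n,n)-G^x(n,n)\big)\;.
$$
The matrix $a$ of (\ref{eq-aM}) depends only on the slices before $n$. Hence (\ref{eq-res2}) gives
\begin{equation}
\label{eq-increment}
a\,\Tt_x\,a^t\;=\;\EE_{>n+\ell}\,(R-R^x)\;.
\end{equation}
This first holds for $\im z>0$. By bounded convergence on the right side, it also holds for the boundary values at almost every real energy.

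\begin{lemma}
\label{lem-martingale}
There is $n$ with $\ell+1\leq n\leq J(\ell+1)$ such that, for every $x$,
$$
\langle\,\|a\,\Tt_x\,a^t\|^2\,\rangle_0\;\leq\;4L\,\delta^2\;.
$$
\end{lemma}

\noindent{\bf Proof.} Set $D_n=\EE_{>n+\ell}R-\EE_{>n-1}R$. For $n=k(\ell+1)$, $k=1,\ldots,J$, these are increments of a martingale over disjoint intervals. They are thus orthogonal, and their mean square Hilbert--Schmidt norms sum to at most $\langle\|R\|_\HS^2\rangle_0\leq L$. So one of them satisfies $\langle\|D_n\|_\HS^2\rangle_0\leq L/J$. The right side of (\ref{eq-increment}) equals $D_n-D_n^x$, and $D_n^x$ is distributed like $D_n$. \hfill$\Box$

\vspace{.2cm}

We fix this $n$ from now on. Note that $n\geq N+2$, so Lemma~\ref{lem-count} applies.

\subsection{The outer factor}
\label{sec-outer}

We use the factorization theorem \cite{WM,HL} in the following form. If $w$ is a measurable function on $\RR$ with values in the positive definite matrices, and $w$ and $w^{-1}$ are bounded, then there is an analytic matrix function $Q$ on the upper half-plane such that $Q$ and $Q^{-1}$ are bounded and $Q^*Q=w$ almost everywhere on $\RR$.

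For each configuration of the slices before $n$, apply this to
$$
w\;=\;\delta^2+b^2\;,\qquad b\;=\;\min\{e^{-\sigma}|a|,1\}\;,\qquad |a|\;=\;(a^*a)^{1/2}\;,
$$
where the minimum is defined by functional calculus. The factor $Q$ enters only inequalities for a fixed configuration, so no measurable choice is needed. Set
$$
\Pp\;=\;\tfrac12\log\det(w/\delta^2)\;,\qquad\mbox{so that}\qquad 0\;\leq\;\Pp\;\leq\;31\,\sigma L\;.
$$

\begin{lemma}
\label{lem-outer}
For $\im z>0$, one has $\|Q(z)\|^2\leq2$ and
\begin{equation}
\label{eq-det}
\sum_{j=1}^L\log\frac{s_j(Q(z))}{\delta}\;=\;P_z[\Pp]\;,\qquad
Q(z)^*Q(z)\;\leq\;\delta^2+\im M(z)\;.
\end{equation}
At almost every real energy, every $L\times L$ matrix $X$ satisfies
\begin{equation}
\label{eq-cross}
\|QXQ^t\|\;\leq\;\|aXa^t\|+3\,\delta\,\|X\|\;.
\end{equation}
\end{lemma}

\noindent{\bf Proof.} The function $\log|\det Q|$ is bounded and harmonic, which gives the identity. For each vector $u$, subharmonicity of $\|Qu\|^2$ shows that $Q(z)^*Q(z)\leq P_z[w]$. On the real axis, $w\leq2$ and $w\leq\delta^2+a^*a=\delta^2+\im M$. Since $M$ is bounded and analytic, $P_z[\im M]=\im M(z)$. This proves both bounds on $Q(z)$.

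On the real axis, $Q=Uw^{1/2}$ with $U$ unitary, and $w^{1/2}=b+b'$ with $\|b'\|\leq\delta$. Moreover $\|b\|\leq1$, and $b=ca$ for a contraction $c$ because $b^2\leq a^*a$. Expanding $(b+b')X(b+b')^t$ gives (\ref{eq-cross}). \hfill$\Box$

\subsection{Norm of the outer factor}

The following proposition is the only place where the potential has to be genuinely random.

\begin{proposi}
\label{prop-norm}
On the line $\im z=\eta$, outside a set of probability at most $3e^{-2\sigma/5}$,
$$
\|Q(z)\|\;\leq\;e^{18\sigma}\,\delta\;.
$$
\end{proposi}

\noindent{\bf Proof.} By Lemma~\ref{lem-kolmogorov}, the entries of $Q\Tt_xQ^t$ are in the Smirnov class. Hence (\ref{eq-jensen}) and (\ref{eq-cross}) give
\begin{equation}
\label{eq-upper}
\|Q(z)\Tt_x(z)Q(z)^t\|^{1/2}\;\leq\;P_z[f_x]\;,\qquad
f_x\;=\;\|a\Tt_xa^t\|^{1/2}+(3\delta\|\Tt_x\|)^{1/2}\;.
\end{equation}
Lemmas~\ref{lem-martingale} and \ref{lem-kolmogorov} show that $\langle f_x\rangle_0=\Oo(L^2\delta^{1/2})$.

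Next we bound the left side of (\ref{eq-upper}) from below. Let $\Gamma=G_{[0,n+\ell]}(n,n)$, evaluated at $z$. This matrix is not affected by $\EE_{>n+\ell}$. So Lemma~\ref{lem-range} and $\eta\leq\delta$ imply
$$
\|\Tt_x(z)-(\Gamma-\Gamma^x)\|\;\leq\;2\delta\;.
$$
Let $e_x$ be the $x$th basis vector of $\CC^L$ and put $d_x=\lambda(v'-v(n,x))$. By (\ref{eq-schur}), $(\Gamma^x)^{-1}=\Gamma^{-1}+d_x\,e_xe_x^t$. As $\Gamma$ is symmetric,
$$
\Gamma-\Gamma^x\;=\;t_x\,(\Gamma e_x)(\Gamma e_x)^t\;,\qquad
t_x\;=\;\frac{d_x}{1+d_x\,e_x^t\Gamma e_x}\;.
$$
Consequently $Q(z)(\Gamma-\Gamma^x)Q(z)^t$ has norm $|t_x|\,\|Q(z)\Gamma e_x\|^2$. Comparing with (\ref{eq-upper}) and using $\|Q(z)\|^2\leq2$, we obtain
\begin{equation}
\label{eq-onesite}
|t_x|^{1/2}\,\|Q(z)\Gamma e_x\|\;\leq\;P_z[f_x]+2\delta^{1/2}\;.
\end{equation}

Let $\EE'$ be the average over $v'$ alone. Neither $Q$ nor $\Gamma$ depends on $v'$. Since $|t_x|\geq(|d_x|^{-1}+\|\Gamma\|)^{-1}$, condition (\ref{eq-c0}) gives
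$$
\EE'\,|t_x|^{1/2}\;\geq\;c_0\,Y^{-1/2}\;,\qquad Y\;=\;(c_0|\lambda|)^{-1}+\|\Gamma\|\;.
$$
Furthermore,
$$
\sum_x\|Q(z)\Gamma e_x\|\;\geq\;\|Q(z)\Gamma\|\;\geq\;\|Q(z)\|\,/\,\|\Gamma^{-1}\|\;.
$$
Averaging (\ref{eq-onesite}) over $v'$ and summing over $x$ therefore yields
$$
\|Q(z)\|\;\leq\;c_0^{-1}\,Y^{1/2}\,\|\Gamma^{-1}\|\;Z\,\delta^{1/2}\;,\qquad
Z\;=\;2L+\delta^{-1/2}\sum_x\EE'P_z[f_x]\;.
$$

The variables $Y$ and $\|\Gamma^{-1}\|$ are tame, the latter by (\ref{eq-schur}). So is $Z$, because $\langle Z\rangle_\eta=\Oo(L^3)$ by (\ref{eq-semigroup}). Outside a set of probability $3e^{-2\sigma/5}$, all three are at most $e^\sigma$. Then $\|Q(z)\|\leq e^{3\sigma}\delta^{1/2}=e^{18\sigma}\delta$. \hfill$\Box$

\section{Lyapunov exponents}
\label{sec-lyap}

\subsection{Closing a quarter of the channels}
\label{sec-step}

A fully open channel contributes about $30\sigma$ to $\Pp$. By Proposition~\ref{prop-norm}, each singular value of $Q(z)$ contributes at most $18\sigma$ to the sum in (\ref{eq-det}). This discrepancy drives the induction.

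\begin{proposi}
\label{prop-step}
For every $N\geq1$ there is $N'\leq e^{161\sigma}N(1+\log N)$ such that
$$
\varphi(N')\;\leq\;\tfrac34\,\varphi(N)+e^{-\sigma/3}\;.
$$
\end{proposi}

\noindent{\bf Proof.} We keep the notation of Section~\ref{sec-reflection}, and let $g$ be as in Lemma~\ref{lem-count}. For $j>g(z)$, the inequality in (\ref{eq-det}) gives $s_j(Q(z))^2\leq\delta^2+\delta^3$, because $\delta^3=e^{-90\sigma}$. For $j\leq g(z)$, use Proposition~\ref{prop-norm}. Outside the exceptional set of that proposition, the identity in (\ref{eq-det}) then gives
$$
P_z[\Pp]\;\leq\;18\,\sigma\,g(z)+L\delta\;.
$$
On the exceptional set, $P_z[\Pp]\leq31\sigma L$. Averaging with (\ref{eq-semigroup}) and Lemma~\ref{lem-count}, we find
\begin{equation}
\label{eq-P}
\langle\Pp\rangle_0\;\leq\;\tfrac{81}4\,\sigma\,\varphi(N)+\Oo(\sigma\rho)\;.
\end{equation}

It remains to remove the lead. By (\ref{eq-res1}), $K_{n-1}=B\,a$ with $B=G_{[0,n-1]}(0,0)^{-1}$. The norm of $B$ is tame by (\ref{eq-schur}), and so is that of $a$. From the definition of $\Pp$,
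$$
\Phi_{29\sigma}(a)\;=\;\Phi_{30\sigma}(e^{-\sigma}a)\;\leq\;\Pp+L\log_+(e^{-\sigma}\|a\|)\;.
$$
Since $\Phi_{28\sigma}(K_{n-1})\leq\Phi_{-\sigma}(B)+\Phi_{29\sigma}(a)$, it follows from (\ref{eq-tame}) that
$$
\langle\Phi_{28\sigma}(K_{n-1})\rangle_0\;\leq\;\langle\Pp\rangle_0+4\rho\;.
$$
Now apply Lemma~\ref{lem-series} to blocks of length $n-1$, with $r=20$, $S=28\sigma$ and $N'=20n$. Together with (\ref{eq-P}), this gives
$$
540\,\sigma\,\varphi(N')\;\leq\;405\,\sigma\,\varphi(N)+\Oo(\sigma\rho)\;.
$$
We have $405/540=3/4$, and $\Oo(\rho)\leq e^{-\sigma/3}$ by (\ref{eq-sigma}). Finally,
$$
N'\;\leq\;20J(\ell+1)\;=\;\Oo\big(e^{160\sigma}N(\sigma+\log N)\big)\;,
$$
which gives the stated bound when $\sigma_0$ is large. \hfill$\Box$

\subsection{Lower bound on the bottom Lyapunov exponent}
\label{sec-iteration}

\begin{theo}
\label{theo-green}
Let $L\geq1$, $\lambda\neq0$ and $0<\epsilon\leq\frac12$. Let $\xi$ be given by {\rm(\ref{eq-xi})}, with $C$ sufficiently large in terms of the single-site distribution. Then, for every $N\geq\xi$,
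$$
\int\PP\left(\|K_N(E)\|\geq e^{-N/\xi}\right)\,\mu_0(dE)\;\leq\;\epsilon\;.
$$
\end{theo}

\noindent{\bf Proof.} Choose
$$
\sigma\;=\;C_0\Big(\log\frac L\epsilon+\big|\log|\lambda|\big|\Big)\;,\qquad
k\;=\;\Big\lceil4\log\frac{16L}\epsilon\Big\rceil\;.
$$
If $C_0$ is large enough in terms of $c_0$, then (\ref{eq-sigma}) holds and $k\leq\sigma$. Starting from $N_0=1$, Proposition~\ref{prop-step} produces lengths $N_1,\ldots,N_k$. Induction shows that $\log N_j\leq162\,j\sigma$ for $j\leq k$, since $1+162\sigma^2\leq e^\sigma$. Thus $2(N_k+1)\leq\xi$ for large $C$. Moreover,
$$
\varphi(N_k)\;\leq\;2L\left(\tfrac34\right)^k+4e^{-\sigma/3}\;\leq\;\frac\epsilon4\;.
$$

Given $N\geq\xi$, put $r=\lfloor N/(N_k+1)\rfloor$, so that $r\geq N/\xi$. If $\|K_N\|\geq e^{-N/\xi}$, then $\|K_N\|\geq e^{-r\sigma}$, and hence $\Phi_{539r\sigma}(K_N)\geq538\,r\sigma$. By Markov's inequality and Lemma~\ref{lem-series} with $S=540\sigma$, the probability of this event is at most
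$$
\frac{540\,r\sigma\,\varphi(N_k)+2r\rho}{538\,r\sigma}\;\leq\;\epsilon\;.
$$
\hfill$\Box$

\vspace{.2cm}

\noindent{\bf Proof} of Theorem~\ref{theo-main}. (i) Let $A_N$ be the upper left $L\times L$ block of $T_N$. It maps $\psi(1)$ to $\psi(N+1)$ for solutions with $\psi(0)=0$. Such solutions also satisfy $\psi(1)=K_N\psi(N+1)$. Hence $K_N=A_N^{-1}$ whenever $K_N$ is defined, which is the case for all $N$ and almost every pair of configuration and energy. Passing to a block does not increase singular values, so
$$
\|K_N\|\;=\;\frac1{s_L(A_N)}\;\geq\;\frac1{s_L(T_N)}\;.
$$
For almost every $E$ with $\gamma_L(E)<1/\xi$, it follows that almost surely $\|K_N(E)\|\geq e^{-N/\xi}$ for all large $N$. By Fatou's lemma and Theorem~\ref{theo-green}, these energies have $\mu_0$-measure at most $\epsilon$.

(ii) Take $\epsilon=L^{-2}$ in (i). As soon as $\log L\geq|\log|\lambda||$, one has $\xi\leq\exp(12\,C\log^2L)$. The measures of the exceptional sets are summable in $L$, so the Borel--Cantelli lemma concludes the proof. \hfill$\Box$

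\section{More insights on the open channels}
\label{sec-insights}

The remarks in this section are heuristic and are not used above.

The loss of a factor $\log L$ in the exponent comes from (\ref{eq-cross}). Lemma~\ref{lem-martingale} says that the symmetric bilinear forms $\Tt_x$ almost vanish on the channels that reach back to the lead. A non-degenerate complex symmetric form can vanish on a subspace of half the dimension. Correspondingly, the mixed terms in (\ref{eq-cross}) are of order $\delta$ rather than $\delta^2$, and Proposition~\ref{prop-norm} gives $\|Q(z)\|\lesssim\delta^{1/2}$. One round of the argument therefore cannot close more than half of the channels. For a polynomial bound, one would like to show, with polynomial constants, that not even a single open channel can annihilate all the forms $\Tt_x$.

The average over the energy plays two roles. It replaces the Wegner estimate in Lemma~\ref{lem-kolmogorov}, and it links real and complex energies in (\ref{eq-upper}). A bound at every energy would seem to require at least a Wegner estimate for Bernoulli potentials in the bulk of the spectrum, with constants controlled in $L$.

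\begin{thebibliography}{WWW}

\bibitem[AM]{AM} M. Aizenman, S. Molchanov, {\sl Localization at large disorder and at extreme energies: an elementary derivation}, Commun. Math. Phys. {\bf 157}, 245--278 (1993).

\bibitem[BGV]{BGV} I. Binder, M. Goldstein, M. Voda, {\sl On fluctuations and localization length for the Anderson model on a strip}, J. Spectr. Theory {\bf 5}, 193--225 (2015).

\bibitem[BL]{BL} P. Bougerol, J. Lacroix, {\sl Products of Random Matrices with Applications to Schr\"odinger Operators}, Birkh\"auser, Boston (1985).

\bibitem[Bou]{Bou} J. Bourgain, {\sl A lower bound for the Lyapounov exponents of the random Schr\"odinger operator on a strip}, J. Stat. Phys. {\bf 153}, 1--9 (2013).

\bibitem[DS]{DS} J. Ding, C. K. Smart, {\sl Localization near the edge for the Anderson Bernoulli model on the two dimensional lattice}, Invent. Math. {\bf 219}, 467--506 (2020).

\bibitem[Dr1]{Dr1} R. Drogin, {\sl Localization of one-dimensional random band matrices}, arXiv:2508.05802.

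\bibitem[Dr2]{Dr2} R. Drogin, {\sl Quantitative Furstenberg theory for large random matrices}, arXiv:2608.22543.

\bibitem[Dur]{Dur} P. L. Duren, {\sl Theory of $H^p$ Spaces}, Academic Press, New York (1970).

\bibitem[GM]{GM} I. Ya. Goldsheid, G. A. Margulis, {\sl Lyapunov indices of a product of random matrices}, Russian Math. Surveys {\bf 44}, 11--71 (1989).

\bibitem[HL]{HL} H. Helson, D. Lowdenslager, {\sl Prediction theory and Fourier series in several variables}, Acta Math. {\bf 99}, 165--202 (1958).

\bibitem[KLS]{KLS} A. Klein, J. Lacroix, A. Speis, {\sl Localization for the Anderson model on a strip with singular potentials}, J. Funct. Anal. {\bf 94}, 135--155 (1990).

\bibitem[Kot]{Kot} S. Kotani, {\sl Ljapunov indices determine absolutely continuous spectra of stationary random one-dimensional Schr\"odinger operators}, in {\sl Stochastic Analysis}, North-Holland, Amsterdam, 225--247 (1984).

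\bibitem[KS]{KS} S. Kotani, B. Simon, {\sl Stochastic Schr\"odinger operators and Jacobi matrices on the strip}, Commun. Math. Phys. {\bf 119}, 403--429 (1988).

\bibitem[LLZ]{LLZ} L. Li, S. Liu, L. Zhang, {\sl Localization near the edge for the lattice Anderson--Bernoulli model on general dimension}, arXiv:2609.30209.

\bibitem[OAI]{OAI} OpenAI, {\sl Pure-point spectrum for the two-dimensional Anderson model at every positive disorder}, preprint, github.com/openai/math (2026).

\bibitem[Sch]{Sch} J. Schenker, {\sl Eigenvector localization for random band matrices with power law band width}, Commun. Math. Phys. {\bf 290}, 1065--1097 (2009).

\bibitem[SB]{SB} H. Schulz-Baldes, {\sl Perturbation theory for Lyapunov exponents of an Anderson model on a strip}, Geom. Funct. Anal. {\bf 14}, 1089--1117 (2004).

\bibitem[SVW]{SVW} C. Shubin, R. Vakilian, T. Wolff, {\sl Some harmonic analysis questions suggested by Anderson--Bernoulli models}, Geom. Funct. Anal. {\bf 8}, 932--964 (1998).

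\bibitem[Tho]{Tho} D. J. Thouless, {\sl Maximum metallic resistance in thin wires}, Phys. Rev. Lett. {\bf 39}, 1167--1169 (1977).

\bibitem[WM]{WM} N. Wiener, P. Masani, {\sl The prediction theory of multivariate stochastic processes I}, Acta Math. {\bf 98}, 111--150 (1957).

\end{thebibliography}

\end{document}
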